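\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\CC{\mathbb C}
\def\DD{\mathbb D}
\def\EE{\mathbb E}
\def\FF{\mathbb F}
\def\cA{\mathcal A}
\def\cX{\mathcal X}
\def\tX{\widetilde{\mathcal X}}
\def\Mbar{\overline M_{g,1}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}
\title[Greatest common divisors and the geometric Bombieri--Lang conjecture]{Greatest common divisors along algebraic flows and the geometric Bombieri--Lang conjecture}
\author{Claude}
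\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the geometric Bombieri--Lang conjecture over complex function fields for all irregular surfaces of general type. We also prove it for varieties of dimension $n$ and Albanese dimension $n-1$ whose Albanese variety is simple or has trivial trace. The main tool is an estimate for common zeros of solutions of algebraic differential equations, modelled on the greatest common divisor estimate of Levin and Wang for algebraic tori.
\end{abstract}
\subjclass[2020]{Primary 14G05; Secondary 11J97, 32H30}
\maketitle

\section{Introduction}

We bound the heights of rational points on varieties of general type over function fields that are fibered in curves over an abelian variety. Throughout, $B$ is a smooth projective complex curve and $K=\CC(B)$.

The geometric Bombieri--Lang conjecture, in its height form, predicts that the $K$-points of a projective variety of general type have bounded height outside a proper closed subset. It implies that such a variety has a Zariski-dense set of $K$-points only if it is dominated by a variety defined over $\CC$; see \cite{Xie} for a survey. Versions of the conjecture are classical for curves \cite{Manin,Grauert}, for subvarieties of abelian varieties \cite{Raynaud,Buium,Hrushovski}, and for varieties with ample cotangent bundle \cite{Noguchi,MD}. Our point of departure is the following recent theorem. A sequence of points is \emph{generic} if every proper closed subset contains only finitely many of its terms.

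\begin{theorem}[Xie, Yuan \cite{XY1,XY2}; Gao \cite{Gao1}]\label{tXYG}
Let $W$ be a projective variety of general type over $K$ with a finite morphism to an abelian variety. Then every generic sequence in $W(K)$ has bounded height.
\end{theorem}

This settles the conjecture when the Albanese map is generically finite. We treat the next case, in which its general fibers are curves.

\begin{theorem}\label{tmain}
Let $X$ be a smooth projective variety of general type over $K$, of dimension $n\ge2$, whose Albanese map has image of dimension $n-1$.
\begin{enumerate}
\item If $\Alb(X)$ has trivial $\overline K/\CC$-trace, then $X(K)$ is not Zariski dense.
\item If $\Alb(X)$ is geometrically simple, then there is a proper closed subset $Z\subset X$ such that $X(K)\setminus Z$ has bounded height.
\end{enumerate}
\end{theorem}

Write $q(X)=\dim\Alb(X)$. For surfaces no condition on the Albanese variety remains.

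\begin{corollary}\label{csurface}
Let $X$ be a smooth projective surface of general type over $K$ with $q(X)>0$. Then there is a proper closed subset $Z\subset X$ such that $X(K)\setminus Z$ has bounded height.
\end{corollary}

\begin{corollary}\label{cirregular}
Let $X$ be a smooth projective variety of general type over $K$, of dimension $n\ge 2$, with $q(X)\ge n-1$. If $\Alb(X)$ has trivial $\overline K/\CC$-trace, then $X(K)$ is not Zariski dense.
\end{corollary}

In Corollary \ref{cirregular}, the case $q>n$ follows from the Mordell--Lang theorem over function fields, and the case $q=n$ is due to Xie and Yuan. What is new in all three statements comes from the following result.

\begin{theorem}\label{tcore}
Let $X$ be a smooth projective variety of general type over $K$. Let $\pi:X\to A$ be a surjective morphism to a nonzero abelian variety whose generic fiber is a geometrically connected curve. Then there is no generic sequence $(x_i)$ in $X(K)$ such that the height of the image of $x_i$ tends to infinity in every nonzero quotient of $A_{\overline K}$.
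\end{theorem}

\begin{remark}
Theorem \ref{tmain} does not cover Albanese varieties that are not simple and have nontrivial trace. There the points may have bounded height in a constant quotient and accumulate at a degenerate fiber, a situation we do not control. Our height bounds are not effective.
\end{remark}

Xie and Yuan observed that sections of large height of an abelian scheme, once rescaled, converge to lines in its fibers. For a finite cover of general type, the lifts of these lines are algebraically degenerate by a theorem of Noguchi, Winkelmann and Yamanoi \cite{NWY07}. For a fibration in curves we have to prove the degeneracy of the lifts, and then show that the original sections cannot stay close to the resulting divisors. The first task is inspired by the following estimate.

\begin{theorem}[Levin, Wang \cite{LW}]
Let $F,G\in\CC[x_1,\dots,x_n]$ be coprime, let $\mathbf g:\CC\to(\CC^*)^n$ be a holomorphic map with Zariski-dense image, and let $\epsilon>0$. Then the counting function of the common zeros of $F(\mathbf g)$ and $G(\mathbf g)$ is at most $\epsilon T_{\mathbf g}(r)$ for $r$ outside a set of finite measure.
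\end{theorem}

Two facts drive their proof. A locus of codimension two imposes only $O(d^{n-2})$ conditions on polynomials of degree $d$, and differentiating along the curve costs almost nothing. We apply these facts to the Taylor coefficients of a solution of an arbitrary algebraic differential equation. If a recurrent solution generates a field of transcendence degree $n$, then the points at which its Taylor expansion depends on at most $n-2$ parameters have density zero (Theorem \ref{tkey}). It follows that the variational equation has only apparent singularities. For the lift of a line, the residue theorem then contradicts the positivity of the relative canonical bundle.

Several other ingredients are adapted from earlier work. For semi-abelian varieties, estimates in codimension two go back to \cite{Yam04,NWY08}, and Gao \cite{Gao2} has proved them for abelian varieties over function fields. The recursion in the proof of Theorem \ref{tkey} is classical (see \cite{Malgrange}), and the bound for its denominators is of the kind found by Popken \cite{Popken}. We construct differential equations by an elementary variant of Demailly's probabilistic count of jet differentials \cite{Demailly}; see \cite{Cadorel} for an algebraic form of that count. The use of residues of the variational equation follows McQuillan \cite{McQuillan} and Brunella \cite{Brunella}. For the translation action on spaces of entire curves, see \cite{MT}.

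Section \ref{sbackground} collects the background. The estimate for common zeros is proved in Section \ref{skey} and applied to lifts of lines in Section \ref{slines}. The results stated above are proved in Section \ref{smain}.

\section{Background material}\label{sbackground}

\subsection{Invariant measures on entire curves}

Let $V$ be a projective variety. We give the set of holomorphic maps $\CC\to V$ the topology of convergence in measure on compact sets, and let $\CC$ act by translation. Fix an invariant probability measure, with expectation $\EE$, for which the area of $\varphi$ over $Q=[0,1)^2$ is integrable. For a line bundle $L$ with a smooth metric, put
\[
T(L)=\EE\int_Q\varphi^*c_1(L).
\]
This does not depend on the metric. If $h(\varphi,z)$ is compatible with translations and has discrete support in $z$, put
\[
\langle h\rangle=\EE\sum_{z\in Q}h(\varphi,z).
\]
By invariance, $Q$ may be replaced in both formulas by any nonnegative weight of integral one. We write line bundles additively.

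\begin{lemma}\label{ldensity}
Suppose that to almost every $\varphi$ there is attached a nonzero bounded holomorphic section $\sigma_\varphi$ of $\varphi^*L$, measurably and compatibly with translations. Then $\langle\ord\sigma\rangle=T(L)$. The same holds for a rational section of $L$ that is defined and nonzero along almost every $\varphi$.
\end{lemma}

\begin{proof}
Let $u=\log\|\sigma_\varphi\|^2$ and $u_R(z)=R^{-2}u(Rz)$. The law of $u(z)$ does not depend on $z$. Hence, along a sequence $R\to\infty$, almost surely $u_R\to0$ in measure.

The current $dd^cu_R$ is the rescaled divisor of $\sigma_\varphi$ minus the rescaled form $\varphi^*c_1(L)$. By the ergodic theorem, each of these converges to a multiple of Lebesgue measure, the first multiple being possibly infinite. The same holds for the pullback of a K\"ahler form that dominates $c_1(L)$. After adding local potentials of these pullbacks, the $u_R$ become subharmonic, locally bounded above, and convergent in measure. So they converge in $L^1_{\rm loc}$. Thus $dd^cu_R\to0$, and the two multiples agree. Now take expectations. A rational section is a quotient of two regular ones.
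\end{proof}

\subsection{Families of curves}\label{ssfamilies}

Let $\pi:X\to A$ be a surjective morphism of smooth projective varieties over $K$ whose generic fiber is a geometrically connected curve of genus $g\ge2$. In this subsection $A$ need not be an abelian variety. Choose a smooth projective model $\cA\to B$ of $A$. After modifying $X$ birationally, we can choose a smooth projective model $\pi:\cX\to\cA$ such that
\[
\omega:=K_\cX-\pi^*K_\cA
\]
is nef on the fibers outside a subset of $\cA$ of codimension two. Indeed, a relative minimal model \cite{BCHM} is smooth in codimension two, and we resolve its singularities.

Wedging with a local volume form on $\cA$ defines a derivation $d_\pi:\mathcal O_\cX\to\omega$. In a local trivialization it is a holomorphic vector field tangent to the fibers, and it is nonzero wherever $\pi$ is smooth.

Let $\Delta\subset\cA$ be a reduced divisor outside which $\pi$ is smooth. Let $\tX\subset\cX\times\Mbar$ be the closure of the graph of the moduli map, which is defined over $\cA\setminus\Delta$. Maps to $\cX$ whose image is not contained in $\pi^{-1}(\Delta)$ lift uniquely to $\tX$.

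Let $H_\cA$ and $H_M$ be the pullbacks to $\tX$ of very ample bundles on $\cA$ and $\Mbar$, with their Fubini--Study forms, and put $H'=H_\cA+H_M$. The map $\tX\to\cA\times\Mbar$ is finite over $\cA\setminus\Delta$. Therefore, for every line bundle $L$ on $\tX$ and all large $m$,
\begin{equation}\label{ebasepoint}
mH'-L\ \text{ has no base points over }\cA\setminus\Delta .
\end{equation}

\begin{lemma}\label{larea}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item If $\varphi:\DD_2\to\tX$ is holomorphic and $\pi\circ\varphi$ meets $\Delta$ at $N$ points, then $\int_{\DD_1}\varphi^*c_1(H_M)\le C(1+N)$.
\item For fixed ample heights, $h(x)\le C(1+h(\pi(x)))$ for all $x\in X(K)$ outside a proper closed subset.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $S$ be a hyperbolic Riemann surface and $\varphi:S\to\tX\setminus\pi^{-1}(\Delta)$ a holomorphic map. The classifying map of the resulting family of pointed curves is non-expanding from the Poincar\'e metric to the Teichm\"uller metric \cite{Royden,EK}. The Teichm\"uller metric dominates a multiple of the Fubini--Study metric on $\Mbar$, because the differentials of plumbing coordinates are quadratic differentials of locally bounded $L^1$-norm \cite{Masur}. Hence
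\begin{equation}\label{eschwarz}
\varphi^*c_1(H_M)\le C\cdot(\text{the Poincar\'e area form of }S).
\end{equation}

For (1), let $\rho$ be the Poincar\'e density of $\DD_2$ minus the $N$ points $z_j$. The Laplacian of $\log\rho$ is $\rho^2-2\pi\sum\delta_{z_j}$. On $\DD_{3/2}$ we have $-C\le\log\rho\le C+\sum\log^+|z-z_j|^{-1}$. Integrating against a cutoff function gives $\int_{\DD_1}\rho^2\le C(1+N)$.

For (2), apply \eqref{eschwarz} and the Gauss--Bonnet formula to $B$ minus the preimage of $\Delta$ and three further points. This bounds $\deg x^*H'$. Then use \eqref{ebasepoint} with $L$ ample.
\end{proof}

Fix a countable algebraically closed field $k_0\subset\CC$ over which all these objects are defined. A complex point is a \emph{very general point} of a $k_0$-subvariety if it lies on that subvariety and on no smaller one.

\begin{definition}
A holomorphic map $\gamma$ from a plane domain to $\cA$ is \emph{transverse} if, for every $z$, one of the following holds: $\gamma(z)$ is a very general point of $\cA$; or $\gamma(z)$ is a very general point of a prime $k_0$-divisor, and $\gamma'(z)$ is not tangent to this divisor.
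\end{definition}

Let $p$ be a very general point of a prime $k_0$-divisor. By generic smoothness, the image of $d\pi$ contains the tangent space of the divisor at every point of $\pi^{-1}(p)$. So for transverse $\gamma$ the surface $\gamma^*\cX$ is smooth, and $\pi$ is smooth at every point of a lift of $\gamma$.

\begin{lemma}\label{lcompact}
Let $\gamma_j\to\gamma$ be a locally uniformly convergent sequence of holomorphic maps from a disc to $\cA$, where the image of $\gamma$ is not contained in $\Delta$. Let $\varphi_j$ be lifts of $\gamma_j$ to $\tX$. Then a subsequence has locally bounded area and converges to a lift $\varphi$ of $\gamma$, locally uniformly outside $\gamma^{-1}(\Delta)$. If $\gamma$ is transverse, the convergence is locally uniform everywhere.
\end{lemma}

\begin{proof}
The smooth fibers are hyperbolic. By Brody's lemma, a subsequence converges outside $\gamma^{-1}(\Delta)$ to a map $\varphi$. By Lemma \ref{larea}, the $H'$-areas are locally bounded.

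Let $H$ be ample on $\tX$, and choose by \eqref{ebasepoint} a section $e$ of $mH'-H$ with $e\circ\varphi\not\equiv0$. Apply the Poincar\'e--Lelong formula to $e\circ\varphi_j$ on a disc whose boundary avoids $\gamma^{-1}(\Delta)$ and the zeros of $e\circ\varphi$. It bounds the $H$-area by $m$ times the $H'$-area plus a convergent boundary term. Thus the areas are locally bounded, and $\varphi$ extends holomorphically.

Suppose now that $\gamma$ is transverse and $\gamma(z_0)\in\Delta$. We work over a small disc about $z_0$, on which each $\gamma_j$ meets $\Delta$ exactly once. By \eqref{eschwarz}, the $H_M$-area of $\varphi_j$ over $|z-z_0|<r$ is $O(1/\log(1/r))$ for large $j$. So no bubble forms in $\Mbar$.

In $\cX$, the graphs $\Gamma_j$ of a subsequence converge to a connected cycle $\Gamma+Z$. Here $\Gamma$ is the graph of $\varphi$, and $Z$ is an effective divisor in the central fiber of $S=\gamma^*\cX$. The surfaces $\gamma_j^*\cX$ are small deformations of $S$, so we may identify them smoothly with $S$. Trivialize the vertical tangent bundle near $\partial\Gamma$, and compute intersection numbers relative to this trivialization.

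The normal bundle of a section is the vertical tangent bundle. Hence $\Gamma^2+\omega\cdot\Gamma=0=\Gamma_j^2+\omega\cdot\Gamma_j$. Since $\Gamma_j-\Gamma$ is homologous to $Z$, subtraction gives
\[
0=2\,\Gamma\cdot Z+Z^2+\omega\cdot Z=\Gamma\cdot Z+\Gamma_j\cdot Z+\omega\cdot Z .
\]
The last term is nonnegative by the choice of $\cX$. The middle term is nonnegative because, at a very general point of $\Delta$, each component of the fiber deforms to a component of the singular fiber of $\gamma_j^*\cX$. Thus $\Gamma\cdot Z=0$, and connectedness gives $Z=0$.
\end{proof}

\begin{lemma}\label{lzeros}
Let $D\subset\cX$ be a prime $k_0$-divisor dominating $\cA$, with canonical section $s$. Let $\varphi$ be a lift of a transverse map, contained in $D$. Then $d_\pi s$ defines a nonzero section $\sigma_\varphi$ of $\varphi^*(D+\omega)$. If $\varphi_j\to\varphi$ locally uniformly and $s\circ\varphi_j\not\equiv0$, then
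\[
\liminf_j\sum_z\chi(z)\ord_z(s\circ\varphi_j)\ \ge\ \sum_z\chi(z)\ord_z\sigma_\varphi
\]
for every continuous $\chi\ge0$ with compact support.
\end{lemma}

\begin{proof}
Fix $z_0$ and put $\gamma=\pi\circ\varphi$. Near $\gamma(z_0)$, the normalization of $D$ is finite over $\cA$ and is branched at most along a smooth divisor transverse to $\gamma$. Its local components are therefore cyclic covers. The component to which $\gamma$ lifts must have degree one.

So near $\varphi(z_0)$ we can write $s=(u-f\circ\pi)s_1$, where $u$ is a fiber coordinate, $f$ is holomorphic, and $\varphi$ lies in $u=f\circ\pi$. We have $s_1\circ\varphi\not\equiv0$, since $\gamma$ lies in no $k_0$-divisor. Up to a unit, $\sigma_\varphi=s_1\circ\varphi$. Apply Hurwitz's theorem to $s_1\circ\varphi_j$.
\end{proof}

\subsection{Sections of abelian schemes}\label{ssabelian}

From now on $A$ is an abelian variety, and $\cA$ is an abelian scheme over a dense open subset of $B$ and $\Delta$ contains the remaining fibers. After enlarging $K$ and $k_0$, we may assume that all abelian subvarieties of $A_{\overline K}$ are defined over $k_0(B)$. For very general $b\in B$, the abelian subvarieties of $\cA_b$ are then the fibers $G_b$ of the abelian subvarieties $G\subset A$.

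Give $B$ a conformal metric of area one. For $b$ outside a closed null set, choose a local coordinate centered at $b$, isometric at $b$, and depending smoothly on $b$. We write $b+z$ for the point with coordinate $z$.

Let $a_i\in A(K)$, and suppose that $\ell_i^2:=\hat h(a_i)\to\infty$, where $\hat h$ is a N\'eron--Tate height. By the Lang--N\'eron theorem we may pass to a subsequence for which $a_i/\ell_i$ converges in the real Mordell--Weil space modulo the trace. We use the following facts from \cite[\S\S2.2, 3.1]{XY2}. There are vectors $v(b)\in\Lie\cA_b$, nonzero for almost every $b$, with two properties.
\begin{enumerate}
\item If $b_i\to b$ and $a_i(b_i)\to p$, where $b$ lies outside a closed null set, then $a_i(b_i+z/\ell_i)$ converges locally uniformly to the line $z\mapsto p+zv(b)$.
\item For every line bundle $L$ on $\cA$,
\begin{equation}\label{ebetti}
\lim_i\ell_i^{-2}\deg a_i^*L=\int_B L_b(v(b))\,db .
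\end{equation}
Here $L_b(v)$ is the density, along $z\mapsto zv$, of the translation-invariant form representing $c_1(L|_{\cA_b})$.
\end{enumerate}
For symmetric ample $L$, formula \eqref{ebetti} is the expression of the canonical height as the integral of the Betti form \cite{GV}. The general case follows by linearity, since an antisymmetric bundle has height $O(\ell_i)$.

\begin{lemma}\label{lnomass}
Suppose that the height of $a_i$ tends to infinity in every nonzero quotient of $A$. Let $\mu$ be a weak limit of the laws of $a_i(b)$, with $b$ uniform on $B$. Then $\mu$ gives mass zero to every proper closed subset of $\cA$.
\end{lemma}

\begin{proof}
We use induction on $\dim A$, the case $A=0$ being clear. By (1), $\mu$ is invariant under the flow $p\mapsto p+zv(b)$. Let $W$ be a proper closed subset. A line not contained in $W$ meets it in a discrete set. By Fubini's theorem, almost every point of $W$ therefore lies on a line contained in $W$.

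Suppose that $\mu(W)>0$. There are countably many abelian subvarieties, so for some $G\ne0$ the set $\{p:p+G_b\subset W\}$ has positive mass. The image of $\mu$ in a model of $A/G$ then charges a proper closed subset, contrary to the induction hypothesis.
\end{proof}

\section{Key Theorem}\label{skey}

Let $k\subset\CC$ be a countable algebraically closed field. By a \emph{recurrent field} we mean the following data:
\begin{itemize}
\item a countable differential field $\FF$ whose constants contain $k$;
\item a compact metrizable space $\Sigma$ with a continuous minimal action of $\CC$;
\item for each $\psi\in\Sigma$, an embedding $u\mapsto u_\psi$ of $\FF$ over $k$ into the differential field of meromorphic functions on $\CC$, compatible with translations.
\end{itemize}
We require that whenever $\psi_j\to\psi$, the functions $u_{\psi_j}$ converge to $u_\psi$ locally uniformly outside a discrete set, and have locally bounded numbers of poles.

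This requirement passes to sums, products and derivatives. By the argument principle it also passes to inverses. So it suffices to check it on generators. We fix an invariant probability measure on $\Sigma$ and use the notation $\langle\,\cdot\,\rangle$ as before.

\begin{lemma}\label{lresidue}
Let $\FF$ be a recurrent field.
\begin{enumerate}
\item For $u\in\FF^*$, the number of zeros and poles of $u_\psi$ in a unit disc is bounded uniformly.
\item If the residues of $\theta\in\FF$ are almost surely real and bounded below by a constant, then $\langle\Res\theta\rangle\le0$.
\item For $u\in\FF^*$, we have $\langle\ord u\rangle=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (1) follows from compactness. Compactness also gives a constant $C$ such that, for every $\psi$, every point of $\CC$ is the center of a circle of radius between $1$ and $2$ on which $|\theta_\psi|\le C$.

Add to the square $[0,R]^2$ the discs bounded by such circles about the integer points of its boundary. The sum of the residues in the resulting region is $O(R)$. The added part contains $O(R)$ poles, so the sum over the square is at most $O(R)$. Taking expectations and dividing by $R^2$ proves (2). For (3), apply (2) to $\pm u'/u$.
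\end{proof}

For $\psi\in\Sigma$ and $z\in\CC$, let $\kappa(\psi,z)\subset\CC$ be the field of finite values $u_\psi(z)$, $u\in\FF$. It contains all Taylor coefficients at $z$ of the elements of $\FF$ that are holomorphic there.

\begin{theorem}\label{tkey}
Let $\FF$ be a recurrent field that is finitely generated as a field over $k$, of transcendence degree $n$. Then for almost every $\psi$,
\[
\trdeg_k\kappa(\psi,z)\ge n-1\qquad\text{for all }z\in\CC .
\]
\end{theorem}

\begin{proof}
Consider a pair at which the inequality fails, and translate so that $z=0$. Choose generators $u_1,\dots,u_N$ of $\FF$. Inverting some of them, we may assume that all are holomorphic at $0$.

We first describe their Taylor coefficients. Let $u$ be one of the generators, and put $\vartheta=z\,d/dz$. Since $u,u',\dots,u^{(n)}$ are algebraically dependent, there is a nonzero polynomial $\Phi\in k[z,Y_0,\dots,Y_n]$ with
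\[
\Phi(z,u,\vartheta u,\dots,\vartheta^nu)=0.
\]
Take $\Phi$ of least degree in the $Y_i$. Then some $\partial\Phi/\partial Y_i$ is nonzero along $u$. Let $\rho$ be the least order at $0$ of these partial derivatives along $u$, and let $c_i$ be their coefficients of $z^\rho$.

Choose $r>\rho$ so large that $p(t)=\sum c_i(t+r)^i$ has no positive integer root. Write $u=u_0+z^rw$, where $u_0$ is the Taylor polynomial of degree $r$ and $w=\sum_{j\ge1}w_jz^j$. Expanding $\Phi$ about $u_0$ and dividing by $z^{r+\rho}$ gives
\[
p(\vartheta)w=z\,\Psi(z,w,\vartheta w,\dots,\vartheta^nw).
\]
The coefficients of $p$ and of the polynomial $\Psi$ lie in the $k$-algebra $R$ generated by the coefficients of the polynomials $u_0$ attached to all the generators. Thus $p(j)w_j$ is a $k$-linear combination of products $\beta w_{j_1}\cdots w_{j_h}$, where $\beta$ is a coefficient of $\Psi$ and $j_1+\dots+j_h\le j-1$.

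Let $R_d$ be the span of the monomials of degree at most $d$ in the generators of $R$, and put
\[
\delta_j=\prod_{i\le j}p(i)^{\lfloor j/i\rfloor},\qquad e_j=\sum_{i\le j}\lfloor j/i\rfloor=O(j\log 2j).
\]
The product $p(j)\delta_{j_1}\cdots\delta_{j_h}$ divides $\delta_j$ factor by factor. Induction gives
\begin{equation}\label{edenominators}
w_j\in\delta_j^{-1}R_{C(j+e_j)},
\end{equation}
with $C$ independent of $j$.

The recursion also shows that the valuation $\nu=\ord_0$ on $\FF$ is determined by the generators, the polynomials $\Phi$, the integers $r$, and the ideal of relations over $k$ among the generators of $R$. So only countably many valuations occur at the pairs in question. It suffices to show that the set of pairs $(\psi,z)$ inducing a given one of them has density $c=0$.

Let $V_d\subset\FF$ be the span of the monomials of degree at most $d$ in $u_1,\dots,u_N$. Then $\dim V_d\gg d^n$. By \eqref{edenominators}, the first $L$ Taylor coefficients of all elements of $V_d$ lie in $\delta^{-1}R_{C(d+L\log L)}$, where $\delta$ is the product of the numbers $\delta_L$ for the $N$ generators. Now $R\subset\kappa(\psi,0)$ has dimension at most $n-2$. Vanishing to order $L$ therefore imposes
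\[
O\bigl(L(d+L\log L)^{n-2}\bigr)
\]
linear conditions over $k$. For a fixed integer $\Lambda$ and $L=\Lambda d$, this is $o(d^n)$. So for large $d$ there is a nonzero $P\in V_d$ with $\nu(P)\ge\Lambda d$.

Put $\lambda=\max(0,-\ord u_1,\dots,-\ord u_N)$. By Lemma \ref{lresidue}, the zeros and poles of $P$ have the same density, so
\[
c\,\Lambda d\le d\,\langle\lambda\rangle<\infty .
\]
Since $\Lambda$ is arbitrary, $c=0$.
\end{proof}

\section{Lifts of lines}\label{slines}

In this section $\pi:X\to A$ is as in Theorem \ref{tcore}. Its generic fiber has genus at least two, and we use the notation of Sections \ref{ssfamilies} and \ref{ssabelian}.

A \emph{very general line} is a nonconstant map $z\mapsto p+zv$ to a fiber $\cA_b$ that passes through a very general point of $\cA$. Its Zariski closure is a coset $p+G_b$. Its closure $M$ in the complex topology is a coset of a real subtorus. The points of $M$ parametrize very general lines with the same direction and the same Zariski closure. The flow on $M$ is minimal, and Haar measure is its only invariant probability measure.

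\begin{lemma}\label{ltransverse}
Almost every line in $M$ is transverse.
\end{lemma}

\begin{proof}
Let $t$ be the image of $p+G_b$ in the abelian scheme with generic fiber $A/G$. It is a very general point. Let $k$ be the algebraic closure of $k_0(t,v)$. The function field of $p+G_b$ over $k$, with the derivation $v$, is a recurrent field on $M$, and its field of values at a point $p'$ is $k(p')$.

By Theorem \ref{tkey}, every point $p'$ of almost every line satisfies $\trdeg_kk(p')\ge\dim G-1$. Since $k_0(p')$ contains $k_0(t)$, we get $\trdeg_{k_0}k_0(p')\ge\dim\cA-1$.

Suppose that $p'$ is a very general point of a $k_0$-divisor. That divisor dominates the quotient scheme and is smooth over it at $p'$. Near $p'$ it therefore cuts $p+G_b$ in a smooth $k$-divisor, of which $p'$ is a generic point over $k$. If $v$ were tangent to this divisor at $p'$, it would be tangent to it everywhere. The divisor would then contain a line, which is impossible because the lines are Zariski dense.
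\end{proof}

\begin{lemma}\label{lpositive}
For every invariant probability measure of finite mean area that is carried by lifts of very general lines, $T(\omega)>0$.
\end{lemma}

\begin{proof}
Let $H$ be ample on $\cX$. The bundle $\omega$ is big on the generic fiber of $\cX\to B$. So for some $m>0$ and some bundle $E$ pulled back from $B$, there is a nonzero section $\sigma$ of $m\omega-H+E$ over $k_0$. It does not vanish on a general fiber of $\pi$ above a very general line.

Let $a$ be the order of $\sigma$ along such a fiber at the point $\varphi(z)$, for general $z$. The integer $a$ is bounded and invariant under translation, so we may assume that it is constant. Then $d_\pi^a\sigma$ defines a nonzero bounded section of $\varphi^*((m+a)\omega-H+E)$. Since $T(E)=0$, Lemma \ref{ldensity} gives $(m+a)T(\omega)\ge T(H)>0$.
\end{proof}

Let $\Sigma$ be the set of all lifts to $\tX$ of the lines in $M$. By Lemma \ref{lcompact}, $\Sigma$ is compact and metrizable, and its members have uniformly bounded area over unit discs. By Lemma \ref{ltransverse}, every invariant probability measure on $\Sigma$ is carried by lifts of transverse lines.

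\begin{proposition}\label{pminimal}
The curves of a minimal closed invariant subset $\Sigma_0\subset\Sigma$ lie in a $k_0$-divisor of $\cX$.
\end{proposition}

\begin{proof}
Algebraic and differential relations pass to limits of translates. By minimality, all curves of $\Sigma_0$ therefore satisfy the same relations. In particular they have the same Zariski closure $Y\subset\cX_b$.

Suppose that $Y$ lies in no $k_0$-divisor. Then $Y$ contains a very general point of $\cX$, so it is of general type. A variety of general type that is generically finite over an abelian variety contains no Zariski-dense entire curve \cite{NWY07}. Hence $Y$ is fibered in curves over $p+G_b$.

Let $k\supset k_0$ be a countable algebraically closed field of definition for $Y$ and $v$. Put $F_0=k(p+G_b)$ and $F=k(Y)$. The differential field $\FF$ generated by $F$ along the curves is a recurrent field on $\Sigma_0$, by Lemma \ref{lcompact}. Fix an invariant probability measure on $\Sigma_0$.

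Choose a rational function $y$ on $\cX$, defined over $k_0$, that is nonconstant on the generic fiber. Let $\partial_1$ be the derivation of $F$ over $F_0$ with $\partial_1y=1$. Let $\partial_0$ be the extension to $F$ of the derivation $v$ with $\partial_0y=0$. Then
\[
f'=(\partial_1f)y'+\partial_0f\qquad(f\in F).
\]

Choose finitely many rational functions $u$ over $k_0$, which we call \emph{charts}, such that wherever $\pi$ is smooth one of them is a regular fiber coordinate. For a chart $u$, put $J=\partial_1u\ne0$. For almost every $\psi$, every point $\psi(z)$ has a chart, and
\[
j(\psi,z):=-\ord_zJ_\psi
\]
is the order along $\psi$ of the rational section $d_\pi y$ of $\omega$. Lemmas \ref{ldensity} and \ref{lpositive} give
\begin{equation}\label{ejpositive}
\langle j\rangle=T(\omega)>0 .
\end{equation}

\smallskip
\emph{Step 1: the derivatives $y',y'',\dots$ are algebraically dependent over $F$.}

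Suppose not. Consider the polynomial ring $F[w,y_1,y_2,\dots]$, in which $w$ has weight $1$ and $y_l$ has weight $l$. Give it the derivation
\[
\partial f=(\partial_1f)y_1+(\partial_0f)w,\qquad \partial y_l=y_{l+1},\qquad \partial w=0 .
\]
For a chart $u$, put $u_l=\partial^lu$. Then $w,u_1,u_2,\dots$ is another system of homogeneous generators. Setting $w=1$ sends $y_l$ to $y^{(l)}$ and $u_l$ to $u^{(l)}$.

Choose a finitely generated $k$-algebra $R$ with fraction field $F$ that is stable under $\partial_0$ and $\partial_1$. Include among its generators all the charts and all the functions $J^{\pm1}$. Let $R_d$ be the span of the monomials of degree at most $d$ in the generators. Let $\lambda(\psi,z)\ge0$ be the largest pole order of a generator.

We have $y_1=J^{-1}(u_1-(\partial_0u)w)$. Each time $\partial$ acts on a coefficient, it adds one factor to the monomial and raises the degree of the coefficient by a bounded amount. Hence
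\begin{equation}\label{echange}
y_l=J^{-1}u_l+\sum_{\mathfrak m} c_{\mathfrak m}\,\mathfrak m,\qquad c_{\mathfrak m}\in R_{C\deg\mathfrak m},
\end{equation}
with $C$ independent of $l$. Here $\mathfrak m$ runs over monomials of weight $l$ in $w,u_1,\dots,u_l$, and either $\mathfrak m=w$ or $\deg\mathfrak m\ge2$.

Fix $0<\eta<1$. For integers $s$ and $N$, consider the monomials of weight $N$ in $w,y_1,\dots,y_s$, and put
\[
a=\frac Ns\sum_{l=1}^s\frac1l .
\]
For such a monomial, let $d_0$ be the exponent of $w$ and let $d_1$ be the number of other factors. Call it \emph{typical} if $d_0\le\eta a$ and $|d_1-a|\le\eta a$. We use the same terms for monomials in $w,u_1,\dots,u_s$. With $e=\trdeg_kF$, we claim that
\begin{equation}\label{econcentration}
\lim_{s\to\infty}\ \limsup_{N\to\infty}\ \frac1{\#\{\text{monomials}\}}\sum_{\text{not typical}}\Bigl(1+\frac{d_0+d_1}a\Bigr)^e=0 .
\end{equation}

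As $N\to\infty$, the fractions of the weight carried by the $s+1$ variables become uniformly distributed on a simplex. So they have the law of $E_l/(E_0+\dots+E_s)$, where the $E_l$ are independent standard exponential variables. In this limit
\[
\frac{d_1}a=\frac{s}{E_0+\dots+E_s}\cdot\frac{\sum_{l=1}^sE_l/l}{\sum_{l=1}^s1/l}.
\]
The numerator of the last fraction has variance less than $2$. Thus $d_1/a\to1$ in probability as $s\to\infty$, and similarly $d_0/a\to0$. The $i$-th moment of $sE_l/(E_0+\dots+E_s)$ is at most $i!$. By Minkowski's inequality, every moment of $(d_0+d_1)/a$ is bounded independently of $s$. This proves \eqref{econcentration}.

We look for a linear combination $P$ of the typical monomials in $w,y_1,\dots,y_s$, with coefficients in $R_{\lfloor\eta a\rfloor}$, such that only typical monomials occur when $P$ is rewritten in any chart. Each coefficient of $P$ provides $\gg(\eta a)^e$ unknowns over $k$. By \eqref{echange}, the vanishing of the coefficient of one monomial in one chart imposes $O((a+d_0+d_1)^e)$ conditions. By \eqref{econcentration}, a nonzero $P$ exists if $s$, and then $N$, are large enough. Its value at $w=1$ is a nonzero element of $\FF$, by homogeneity and our assumption.

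Fix $(\psi,z)$ and a chart $u$ at $\psi(z)$. Put $\hat u_l=J^{-1}u_l$. The functions $u^{(l)}$ are holomorphic at $z$, so $\ord\hat u_l\ge j$. Rewrite \eqref{echange} in terms of the $\hat u_l$. The coefficient of $w$ has order at least $-C\lambda$, and the coefficient of a monomial of degree $d\ge2$ has order at least $-C(d-1)\lambda$, after enlarging $C$.

A typical monomial in $w$ and the $\hat u_l$ has degree at most $(1+2\eta)a$, and it arises from monomials of $P$ of degree at least $(1-\eta)a$. Its coefficient therefore has order at least $-C'\eta a\lambda$. The monomial itself has order at least $d_1j\ge aj-\eta a\lambda$. Consequently
\[
\ord P\ge a\,(j-C''\eta\lambda),
\]
where $C''$ is independent of $\eta$, $s$ and $N$. Lemma \ref{lresidue}(3) gives $\langle j\rangle\le C''\eta\langle\lambda\rangle$. For small $\eta$ this contradicts \eqref{ejpositive}.

\smallskip
\emph{Step 2: the variational equation.}

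Let $m\ge1$ be the least integer such that $y^{(m)}$ is algebraic over $F(y',\dots,y^{(m-1)})$. Then $\FF=F(y',\dots,y^{(m)})$ is finitely generated, of transcendence degree $n=\dim G+m$. Let $\Omega$ be a nonzero invariant top form on $p+G_b$, and put
\[
\Theta=\Omega\wedge dy\wedge dy'\wedge\dots\wedge dy^{(m-1)} .
\]
This form spans $\bigwedge^n\Omega_{\FF/k}$. So its Lie derivative along the derivation of $\FF$ is $\theta\Theta$ for some $\theta\in\FF$. The form $\Theta_u$ defined in the same way with a chart $u$ is $J^m\Theta$.

Fix $\psi$ outside a null set, and a point $z$ at which $\ord_z$ is nontrivial on $\FF$. By Theorem \ref{tkey}, there are $f_1,\dots,f_{n-1}\in\FF$ whose values at $z$ are finite and algebraically independent over $k$. Choose derivations $\delta_1,\dots,\delta_{n-1}$ of $\CC$ over $k$ that are dual to these values. Applying $\delta_i$ to the coefficients of Laurent expansions at $z$ gives a derivation $\xi_i$ from $\FF$ to formal Laurent series. Let $\xi_0$ be ordinary differentiation. All the $\xi_i$ commute with $\xi_0$, and they send functions holomorphic at $z$ to power series.

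By differentiating a function that vanishes at $z$, we find $f_0\in\FF$ with a simple zero there. The matrix $(\xi_if_l)$ at $z$ is triangular and invertible. Therefore
\[
W=\Theta(\xi_0,\dots,\xi_{n-1})\ne0,\qquad W'=\theta W .
\]
For a chart $u$ at $\psi(z)$, the series $J^mW=\Theta_u(\xi_0,\dots,\xi_{n-1})$ has no pole. Hence
\[
\Res_z\theta=\ord_zW\ge m\,j(\psi,z).
\]
At the remaining points, the residue and $j$ both vanish. Since $j$ is bounded, Lemma \ref{lresidue}(2) gives $m\langle j\rangle\le0$. This contradicts \eqref{ejpositive}.
\end{proof}

We now remove the minimality assumption.

\begin{theorem}\label{tlines}
Every lift of a very general line lies in a $k_0$-divisor of $\cX$.
\end{theorem}

\begin{proof}
Let $\varphi\in\Sigma$. The closure of its orbit contains a minimal set. By Proposition \ref{pminimal}, it therefore meets
\[
\Sigma_D=\{\psi\in\Sigma:\psi(\CC)\subset D\}
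\]
for some prime $k_0$-divisor $D$, which necessarily dominates $\cA$. We show that $\varphi\in\Sigma_D$.

Let $s$ be the canonical section of $D$. For $\psi\in\Sigma\setminus\Sigma_D$, put $\mu_\psi=dd^c\log\|s\circ\psi\|^2$. This is the divisor of $s\circ\psi$ minus $\psi^*c_1(D)$.

Fix a smooth bump function $\chi\ge0$ of integral one. Let $f$ be the lower semicontinuous envelope on $\Sigma$ of $\psi\mapsto\int\chi\,d\mu_\psi$, with value $+\infty$ in the interior of $\Sigma_D$. It is bounded below. If $\psi\in\Sigma_D$ lies over a transverse line, Lemmas \ref{lcompact} and \ref{lzeros} give
\[
f(\psi)\ge\sum_z\chi(z)\ord_z\sigma_\psi-\int\chi\,\psi^*c_1(D).
\]
So for every invariant probability measure on $\Sigma_D$, Lemmas \ref{ldensity} and \ref{lpositive} give
\begin{equation}\label{erepel}
\EE f\ge T(D+\omega)-T(D)=T(\omega)>0 .
\end{equation}

Let $\chi_r$ be the average of the translates of $\chi$ over $\DD_r$. We claim that there are $r$, $c>0$ and an open neighborhood $\mathcal U$ of $\Sigma_D$ such that
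\[
\int\chi_r\,d\mu_\psi\ge c\qquad\text{for all }\psi\in\mathcal U\setminus\Sigma_D .
\]
Otherwise, choose $\psi_i\notin\Sigma_D$ with $\int\chi_i\,d\mu_{\psi_i}<1/i$ whose translates by $\DD_i$ all lie within $1/i$ of $\Sigma_D$. The uniform measures on these translates accumulate at an invariant measure on $\Sigma_D$. By lower semicontinuity it satisfies $\EE f\le0$, contrary to \eqref{erepel}.

Suppose that $\varphi\notin\Sigma_D$, and put
\[
U(z)=\int\chi_r(\zeta)\log\|s(\varphi(z+\zeta))\|^2\,d\zeta,\qquad O=\{z:\varphi(\,\cdot+z)\in\mathcal U\}.
\]
The function $U$ is smooth and at most some constant $C$. On $O$ its Laplacian is at least some $c'>0$.

The translates of $\Sigma\setminus\mathcal U$ by $\overline\DD_1$ form a compact set disjoint from $\Sigma_D$. On such a set the integral defining $U$ is bounded below, by Lemma \ref{lcompact} and the compactness theorem for subharmonic functions. Thus $U\ge-C'$ at all points within distance $1$ of $\CC\setminus O$.

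The set $O$ is not all of $\CC$, since a subharmonic function on $\CC$ that is bounded above is constant. But $O$ contains arbitrarily large discs, because the orbit of $\varphi$ accumulates at the invariant set $\Sigma_D$. Enlarge such a disc $|z-z_0|<R$ until it touches $\CC\setminus O$. The maximum principle gives
\[
U(z)\le C-\tfrac{c'}4\bigl(R^2-|z-z_0|^2\bigr).
\]
At distance $1$ from the point of contact, this yields $-C'\le C-c'(2R-1)/4$. This is false for large $R$.
\end{proof}

\section{Proof of the Main Theorems}\label{smain}

\begin{proof}[Proof of Theorem \ref{tcore}]
Suppose that such a sequence $(x_i)$ exists. We use the notation of Section \ref{sbackground}, with $a_i=\pi(x_i)$. After discarding finitely many terms, we regard the $x_i$ as sections $B\to\tX$.

\smallskip
\emph{The limit measure.}
For $b$ uniform on $B$, consider the random curve
\[
\varphi_{i,b}(z)=x_i(b+z/\ell_i),
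\]
extended by a constant outside its domain. By Lemma \ref{lnomass}, with probability close to one the point $a_i(b)$ stays outside a small neighborhood of $\Delta$. By Lemma \ref{lcompact}, the laws of the $\varphi_{i,b}$ are therefore tight. Pass to a convergent subsequence, and realize the convergence almost surely by Skorokhod's theorem.

The limit law is invariant under translation, because moving $b$ by $z/\ell_i$ changes its distribution by $o(1)$. By Lemma \ref{lnomass}, the limit $\varphi$ is almost surely a lift of a very general line. Given the closure $M$ of this line, the line is distributed according to Haar measure. So it is almost surely transverse, by Lemma \ref{ltransverse}. Hence the convergence is almost surely locally uniform, by Lemma \ref{lcompact}.

Let $\chi\ge0$ be a smooth radial function of integral one, supported in $\DD_{1/2}$. For a positive measure $\alpha$ on $B$, Fubini's theorem gives
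\begin{equation}\label{efubini}
\int_B\Bigl(\int_B\chi\bigl(\ell_i\operatorname{dist}(b,b')\bigr)\,d\alpha(b')\Bigr)db=(1+o(1))\,\ell_i^{-2}\alpha(B),
\end{equation}
uniformly in $\alpha$. We call the inner integral the \emph{local mass} of $\alpha$ at $b$.

By Lemma \ref{larea}(2), the degrees of the $x_i$ are $O(\ell_i^2)$. By \eqref{efubini} and Fatou's lemma, $\varphi$ has finite mean area. For a line bundle $L$ on $\cA$, the number $T(L)$ is the right side of \eqref{ebetti}. Thus
\begin{equation}\label{ebase}
\lim_i\ell_i^{-2}\deg a_i^*L=T(L).
\end{equation}

\smallskip
\emph{No degree is lost in the limit.}
We claim that
\begin{equation}\label{enoloss}
\lim_i\ell_i^{-2}\deg x_i^*H'=T(H').
\end{equation}
By \eqref{ebase}, it is enough to prove this for $H_M$.

Let $N_i(b)$ be the local mass of the divisor $a_i^*\Delta$, formed with a radial weight that is positive on $\overline\DD_3$ in place of $\chi$. By Hurwitz's theorem, $N_i$ converges almost surely to the corresponding weighted number of intersections of $\pi\circ\varphi$ with $\Delta$. By \eqref{efubini}, \eqref{ebase} and Lemma \ref{ldensity}, the expectations also converge. So the $N_i$ are uniformly integrable.

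By Lemma \ref{larea}(1), the local mass of $x_i^*c_1(H_M)$ is at most $C(1+N_i(b))$. It is therefore uniformly integrable too. It converges almost surely to $\int\chi\,\varphi^*c_1(H_M)$, and \eqref{enoloss} follows from \eqref{efubini}.

\smallskip
\emph{The contradiction.}
There are countably many $k_0$-divisors. By Theorem \ref{tlines}, there is a prime $k_0$-divisor $D\subset\cX$, dominating $\cA$, that contains $\varphi$ with positive probability. Write $T=T_{\rm in}+T_{\rm out}$ for the contributions of the curves that are, and are not, contained in $D$. By Lemma \ref{lpositive},
\[
T_{\rm in}(\omega)>0 .
\]

Since $(x_i)$ is generic, $x_i\notin D$ for large $i$. We bound the local masses of the effective divisors $x_i^*D$ from below. When $\varphi\not\subset D$ we use Hurwitz's theorem, and when $\varphi\subset D$ we use Lemma \ref{lzeros}. Fatou's lemma, \eqref{efubini} and Lemma \ref{ldensity} then give
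\begin{equation}\label{eD}
\liminf_i\ell_i^{-2}\deg x_i^*D\ \ge\ T_{\rm out}(D)+T_{\rm in}(D+\omega)=T(D)+T_{\rm in}(\omega).
\end{equation}

Take $m$ as in \eqref{ebasepoint} for $L=D$. By Fubini's theorem, some section of $mH'-D$ is not identically zero along almost every $\varphi$. By genericity, it is not identically zero along $x_i$ for large $i$. Counting its zeros in the same way gives
\begin{equation}\label{eresidual}
\liminf_i\ell_i^{-2}\deg x_i^*(mH'-D)\ \ge\ T(mH'-D).
\end{equation}
Adding \eqref{eD} and \eqref{eresidual} and using \eqref{enoloss}, we obtain
\[
mT(H')\ge mT(H')+T_{\rm in}(\omega),
\]
which is absurd.
\end{proof}

To pass from sequences to closed subsets, we use a standard remark. If the height on $X(K)$ is unbounded outside every proper closed subset, then there is a generic sequence whose heights tend to infinity. To construct it, take each $d\le i$ and each subset of $\{x_1,\dots,x_{i-1}\}$ that lies on a hypersurface section of degree $d$, and intersect all the sections of degree $d$ through that subset. Choose $x_i$ of height at least $i$ outside these finitely many closed sets. Then any hypersurface section contains only finitely many terms. In the same way, a Zariski-dense set of points contains a generic sequence.

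\begin{proof}[Proof of Theorem \ref{tmain}]
Suppose that the conclusion fails. Then there is a generic sequence $(x_i)$ in $X(K)$, and in case (2) we may assume that $h(x_i)\to\infty$. We are free to replace $K$ by a finite extension.

Let $X\to Y\to\Alb(X)$ be the Stein factorization of the Albanese map, and let $y_i\in Y(K)$ be the image of $x_i$. The generic fiber of $X\to Y$ is a curve of genus at least two. In case (2), Lemma \ref{larea}(2), applied to smooth models, shows that $h(y_i)\to\infty$.

By Kawamata's structure theorem \cite[Th.~13]{Kawamata}, $Y$ has a finite \'etale cover $\widetilde G\times W$. Here $\widetilde G$ is isogenous to an abelian subvariety $G\subset\Alb(X)$, and $W$ is of general type and finite over $\Alb(X)/G$.

Suppose first that $\dim W>0$. By the Chevalley--Weil theorem, the $y_i$ lift to this cover over one finite extension of $K$. Their images in $W$ form a generic sequence, which has bounded height by Theorem \ref{tXYG}. In case (1), the abelian variety $\Alb(X)/G$ has trivial trace. It therefore has only finitely many points of bounded height, which contradicts genericity. In case (2), we have $G=0$, so $h(y_i)$ is bounded. This is again a contradiction.

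Thus $W$ is a point, and $Y$ is an abelian variety isogenous to $\Alb(X)$. In case (1), the images of the $y_i$ in any nonzero quotient of $Y$ form a generic sequence in an abelian variety with trivial trace, so their heights tend to infinity. In case (2), every nonzero quotient is isogenous to $Y$, and the same conclusion holds. In both cases we have contradicted Theorem \ref{tcore}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{csurface}]
It suffices to show that every generic sequence in $X(K)$ has bounded height. Let $X\to Y\to\Alb(X)$ be the Stein factorization. If $Y$ is a surface, it is birational to $X$, and we apply Theorem \ref{tXYG}. If $Y$ is a curve of genus at least two, the images in $Y$ have bounded height \cite{Manin,Grauert}, and we apply Lemma \ref{larea}(2). Otherwise $Y$ and $\Alb(X)$ are elliptic curves, and Theorem \ref{tmain}(2) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cirregular}]
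If the Albanese map is not surjective, its image is not a translate of an abelian subvariety, since it generates $\Alb(X)$. Its $K$-points are then not dense, by the Mordell--Lang theorem over function fields \cite{Buium,Hrushovski}.

If the Albanese map is surjective, then $q(X)$ is $n$ or $n-1$. When $q(X)=n$, apply Theorem \ref{tXYG} to the Stein factorization, and use that $\Alb(X)(K)$ has only finitely many points of bounded height. When $q(X)=n-1$, apply Theorem \ref{tmain}(1).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon, and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. \textbf{23} (2010), 405--468.

\bibitem{Brunella} M. Brunella, \emph{Courbes enti\`eres et feuilletages holomorphes}, Enseign. Math. \textbf{45} (1999), 195--216.

\bibitem{Buium} A. Buium, \emph{Intersections in jet spaces and a conjecture of S. Lang}, Ann. of Math. \textbf{136} (1992), 557--567.

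\bibitem{Cadorel} B. Cadorel, \emph{Generalized algebraic Morse inequalities and Hasse--Schmidt jet differentials}, arXiv:2604.19207.

\bibitem{Demailly} J.-P. Demailly, \emph{Holomorphic Morse inequalities and the Green--Griffiths--Lang conjecture}, Pure Appl. Math. Q. \textbf{7} (2011), 1165--1207.

\bibitem{EK} C. Earle and I. Kra, \emph{On holomorphic mappings between Teichm\"uller spaces}, Contributions to Analysis, Academic Press, 1974, 107--124.

\bibitem{Gao1} G. Gao, \emph{A complete proof of the geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}, arXiv:2511.17010.

\bibitem{Gao2} G. Gao, \emph{GCD and ABC inequalities for abelian varieties over function fields}, arXiv:2610.20379.

\bibitem{GV} T. Gauthier and G. Vigny, \emph{The geometric dynamical Northcott and Bogomolov properties}, arXiv:1912.07907.

\bibitem{Grauert} H. Grauert, \emph{Mordells Vermutung \"uber rationale Punkte auf algebraischen Kurven und Funktionenk\"orper}, Publ. Math. IH\'ES \textbf{25} (1965), 131--149.

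\bibitem{Hrushovski} E. Hrushovski, \emph{The Mordell--Lang conjecture for function fields}, J. Amer. Math. Soc. \textbf{9} (1996), 667--690.

\bibitem{Kawamata} Y. Kawamata, \emph{Characterization of abelian varieties}, Compositio Math. \textbf{43} (1981), 253--276.

\bibitem{LW} A. Levin and J. T.-Y. Wang, \emph{Greatest common divisors of analytic functions and Nevanlinna theory on algebraic tori}, J. Reine Angew. Math. \textbf{767} (2020), 77--107.

\bibitem{Malgrange} B. Malgrange, \emph{Sur le th\'eor\`eme de Maillet}, Asymptotic Anal. \textbf{2} (1989), 1--4.

\bibitem{Manin} Yu. I. Manin, \emph{Rational points on algebraic curves over function fields}, Izv. Akad. Nauk SSSR Ser. Mat. \textbf{27} (1963), 1395--1440.

\bibitem{MD} M. Martin-Deschamps, \emph{Propri\'et\'es de descente des vari\'et\'es \`a fibr\'e cotangent ample}, Ann. Inst. Fourier \textbf{34} (1984), 39--64.

\bibitem{Masur} H. Masur, \emph{The extension of the Weil--Petersson metric to the boundary of Teichm\"uller space}, Duke Math. J. \textbf{43} (1976), 623--635.

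\bibitem{MT} S. Matsuo and M. Tsukamoto, \emph{Brody curves and mean dimension}, J. Amer. Math. Soc. \textbf{28} (2015), 159--182.

\bibitem{McQuillan} M. McQuillan, \emph{Diophantine approximations and foliations}, Publ. Math. IH\'ES \textbf{87} (1998), 121--174.

\bibitem{Noguchi} J. Noguchi, \emph{A higher dimensional analogue of Mordell's conjecture over function fields}, Math. Ann. \textbf{258} (1981/82), 207--212.

\bibitem{NWY07} J. Noguchi, J. Winkelmann, and K. Yamanoi, \emph{Degeneracy of holomorphic curves into algebraic varieties}, J. Math. Pures Appl. \textbf{88} (2007), 293--306.

\bibitem{NWY08} J. Noguchi, J. Winkelmann, and K. Yamanoi, \emph{The second main theorem for holomorphic curves into semi-abelian varieties II}, Forum Math. \textbf{20} (2008), 469--503.

\bibitem{Popken} J. Popken, \emph{\"Uber arithmetische Eigenschaften analytischer Funktionen}, thesis, Groningen, 1935.

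\bibitem{Raynaud} M. Raynaud, \emph{Around the Mordell conjecture for function fields and a conjecture of Serge Lang}, Algebraic Geometry (Tokyo/Kyoto, 1982), Lecture Notes in Math. 1016, Springer, 1983, 1--19.

\bibitem{Royden} H. L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, Advances in the Theory of Riemann Surfaces, Ann. of Math. Studies 66, 1971, 369--383.

\bibitem{Xie} J. Xie, \emph{Recent progress on the geometric Bombieri--Lang conjecture}, arXiv:2607.02165.

\bibitem{XY1} J. Xie and X. Yuan, \emph{Partial heights, entire curves, and the geometric Bombieri--Lang conjecture}, arXiv:2305.14789.

\bibitem{XY2} J. Xie and X. Yuan, \emph{The geometric Bombieri--Lang conjecture for ramified covers of abelian varieties}, arXiv:2308.08117.

\bibitem{Yam04} K. Yamanoi, \emph{Holomorphic curves in abelian varieties and intersections with higher codimensional subvarieties}, Forum Math. \textbf{16} (2004), 749--788.

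\end{thebibliography}

\end{document}
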